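\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corollaryA}{Corollary A}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\haus}{\mathcal{H}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Beurling's estimate in space]{The sharp Beurling estimate for $n$-subharmonic functions in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $3\le n\le 6$. We prove that a bounded non-negative $n$-subharmonic function in the unit ball of $\R^n$ which has a zero on every sphere about the origin is $O(|x|^{1/n})$. The exponent is attained when the zero set is a ray. This gives the optimal boundary H\"older exponent for $n$-harmonic functions in domains with connected complement, and sharp exponential integrability with respect to the equilibrium measure of a continuum. We also obtain the sharp estimate for equations with measurable coefficients, and we show that in this generality it holds if and only if $n\le 6$. In all higher dimensions it holds with half the exponent.
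\end{abstract}

\maketitle

\section{Introduction}

Beurling's thesis \cite{Beurling} contains two estimates that have become basic in function theory. One bounds the distribution of boundary values in the Dirichlet space, and led to the theorem of Chang and Marshall \cite{CM}. The other solves Milloux's problem, and can be stated as follows.

\begin{theoremA}[Beurling (1933), \cite{Beurling}]
Let $u$ be continuous and subharmonic in the unit disk, with $0\le u\le1$. Let $E$ be the set of $t\in(0,1)$ for which $u$ has a zero on the circle $|z|=t$. Then, with an absolute constant $C$,
\[
u(z)\le C\exp\Big(-\frac12\int_{E\cap(|z|,1)}\frac{\dd t}{t}\Big).
\]
\end{theoremA}

The function $\operatorname{Re}\sqrt z$, which vanishes on a ray, shows that $1/2$ cannot be increased. Wiman's theorem on entire functions of order less than $1/2$ is one consequence. Here is another.

\begin{corollaryA}
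In a bounded simply connected plane domain, boundary data of class $C^\gamma$, $0<\gamma<1/2$, have a harmonic extension of class $C^\gamma$ up to the boundary.
\end{corollaryA}

The first of Beurling's estimates has been carried to space. Poggi-Corradini and Rajala \cite{PR} did so for quasiregular mappings. Pankka, Poggi-Corradini and Rajala \cite{PPR} found the sharp exponent for monotone Sobolev functions, and hence for $n$-harmonic functions.

For the second estimate the situation is different. Bounds with some positive exponent are known, see Granlund, Lindqvist and Martio \cite{GLM}, Martio \cite{Martio} and \cite[Chapter 6]{HKM}. Theorems of Wiman type are proved in \cite{MMV}. There is also a natural candidate for the extremal function: Akman, Lewis and Vogel \cite{ALV} showed that the homogeneous $p$-harmonic function vanishing on a ray has degree $1-(n-1)/p$ when $p>n-1$, which is $1/n$ when $p=n$. As far as we know, it was not known for any $n\ge3$ whether the ray is extremal. The classical proofs use superposition, the star function, or Carleman's differential inequality with a linear eigenvalue problem, and all three depend on linearity.

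In this paper we prove that the ray is extremal when $3\le n\le6$. The proof applies to the equations with measurable coefficients that arise from quasiregular mappings, and for these the restriction $n\le6$ turns out to be necessary.

\section{Main results}\label{sec:main}

Throughout, $n\ge3$. We write $B(r)$ and $S(r)$ for the ball and the sphere of radius $r$ about the origin, $B^n=B(1)$, and $\omega_{k}=\haus^k(S^k)$.

Let $H\ge1$, and let $G$ be a measurable field of symmetric matrices with $I\le G\le H^2I$. Set
\[
\A(x,\xi)=(G(x)\xi\cdot\xi)^{(n-2)/2}\,G(x)\xi .
\]
We call a continuous function $u\in W^{1,n}_{\rm loc}$ an \emph{$H$-subsolution} if, for some such $G$,
\[
\int\A(x,\nabla u)\cdot\nabla\phi\dd x=-\int\phi\dd\mu
\]
for all test functions $\phi$, with a non-negative Radon measure $\mu$, the Riesz measure of $u$. Multiplying $G$ by a positive constant does not change the subsolutions. The $1$-subsolutions are the continuous $n$-subharmonic functions, see \cite[Chapter 7]{HKM}. By the maximum principle, $M(r)=\max_{S(r)}u$ is non-decreasing. Finally, put
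\[
\kappa=1\quad\text{if } n\le6,\qquad \kappa=2\quad\text{if } n\ge7 .
\]

\begin{theorem}\label{thm:beurling}
Let $u$ be an $H$-subsolution in $B^n$ with $0\le u\le1$, and let $E$ be the set of $t\in(0,1)$ for which $u$ has a zero on $S(t)$. Then
\[
M(r)\le C(n)\exp\Big(-\frac1{\kappa nH}\int_{E\cap(r,1)}\frac{\dd t}{t}\Big),\qquad 0<r<1 .
\]
\end{theorem}

In particular, if $n\le6$ and $u$ is $n$-subharmonic and vanishes on a continuum joining $0$ to $S(1)$, then $u(x)\le C|x|^{1/n}$.

Theorem \ref{thm:beurling} is the limiting case of an estimate in terms of solid angle. Let $\varphi$ be the angle between $x$ and $e_n$. For $0<\vartheta\le\pi$ there are a number $\lambda=\lambda(\vartheta)>0$ and a positive $n$-harmonic function
\begin{equation}\label{eq:U}
U(x)=|x|^{\lambda}f(\varphi),\qquad f(0)=1,
\end{equation}
in the cone $\{\varphi<\vartheta\}$ which vanishes on the boundary. For $\vartheta<\pi$ this is due to Krol' \cite{Krol} and Tolksdorf \cite{Tolksdorf}, and then $f\in C^1[0,\vartheta]$. For $\vartheta=\pi$ we have $\lambda=1/n$, and we give a formula for $f$ below.

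\begin{theorem}\label{thm:angle}
Let $0<\vartheta\le\pi$, and let $u$ be an $H$-subsolution in $B^n$ with $0\le u\le1$. Let $E\subset(0,1)$ be measurable. Suppose that, for every $t\in E$, the function $u$ has a zero on $S(t)$ and the area of $S(t)\cap\{u>0\}$ is at most that of $S(t)\cap\{\varphi<\vartheta\}$. Then
\[
M(r)\le C(n,\vartheta)\exp\Big(-\frac{\lambda(\vartheta)}{\kappa H}\int_{E\cap(r,1)}\frac{\dd t}{t}\Big),\qquad 0<r<1 .
\]
\end{theorem}

For $n\le6$ both theorems are sharp for every $H$. Indeed, extend $U$ by zero. Then $U(|x|^{1/H-1}x)$ is an $H$-subsolution, with $G$ equal to $H^2$ in the radial direction and to $1$ in the tangential directions, and it is homogeneous of degree $\lambda/H$. The same dependence on $H$ appears in the planar theorem of Piccinini and Spagnolo \cite{PS}. For the Laplacian in space, estimates by solid angle go back to Huber \cite{Huber} and Friedland and Hayman \cite{FH}.

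The next result shows that one cannot take $\kappa=1$ in higher dimensions.

\begin{theorem}\label{thm:example}
Let $n\ge7$. There is $\delta=\delta(n)>0$ such that for every sufficiently large $H$ there is a non-negative $H$-subsolution in $\R^n$ which vanishes on a ray from the origin and satisfies
\[
C^{-1}r^{(1-\delta)/(nH)}\le M(r)\le Cr^{(1-\delta)/(nH)},\qquad r>0 .
\]
\end{theorem}

For the $n$-Laplacian itself in dimensions $n\ge7$, our results place the best exponent between $1/(2n)$ and $1/n$. We do not determine it.

We give three applications. The first is Corollary A in space.

\begin{corollary}\label{cor:holder}
Let $n\le6$, and let $\Omega\subset\R^n$ be a bounded domain with connected complement. If $0<\gamma<1/n$, then the $n$-harmonic extension of every function in $C^\gamma(\partial\Omega)$ belongs to $C^\gamma(\bar\Omega)$. In a ball with a radial slit this fails for every $\gamma\in(1/n,1]$.
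\end{corollary}

The second concerns the subject of \cite{PPR}, exponential integrability of traces, but now on an arbitrary continuum. For a non-degenerate continuum $K\subset B^n$, let $u_K$ be $n$-harmonic in $B^n\setminus K$, equal to $0$ on $K$ and to $1$ on $S(1)$. Its Riesz measure $\mu_K$ is the equilibrium measure of $K$.

\begin{corollary}\label{cor:exp}
Let $n\le6$. Then $\mu_K(B(x,r))\le Cr^{(n-1)/n}$ for all balls, and
\[
\int_K\exp\Big(\frac{n-1}{n}\,\omega_{n-1}^{1/(n-1)}\big(|v|/\|\nabla v\|_n\big)^{n/(n-1)}\Big)\dd\mu_K\le C
\]
for all non-zero Lipschitz functions $v$ on $\bar B^n$ vanishing on $S(1)$. Here $C=C(n,K)$. When $K$ is a radius of $\bar B(1/2)$, neither the power of $r$ nor the constant in the exponential can be increased.
\end{corollary}

For $n=2$ the constant in the exponential would be $\pi$, as in the Chang--Marshall theorem. The third application is a Wiman theorem with an explicit order. We do not claim that this order is sharp for mappings.

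\begin{corollary}\label{cor:wiman}
Let $g\colon\R^n\to\R^n$ be a non-constant quasiregular mapping with outer and inner dilatations $K_O$ and $K_I$, and let $\gamma^{-1}=\kappa n(K_OK_I)^{1/n}$. If $\liminf_{r\to\infty}r^{-\gamma}\log\max_{S(r)}|g|=0$, then $\limsup_{r\to\infty}\min_{S(r)}|g|=\infty$.
\end{corollary}

Our starting point is the level set integral $\int_{\{u=s\}}|\nabla u|^{n-1}\dd\haus^{n-1}$, on which the proof in \cite{PPR} is built. We localize it to $B(r)$. For subsolutions it is then controlled by the flux of $u$ through $S(r)\cap\{u>s\}$. We thus have two ways to compare a level $s$ on $S(r)$ with a level of $U$: by the area of $\{u>s\}$, and by the flux. This gives two angles $\theta$ and $\varphi$, which agree when $u=U$. As in Carleman's method we then prove a differential inequality in $r$. Its sharp constant comes from the spherical isoperimetric inequality and a calibration $W(\varphi,\theta)$, in the sense of Weierstrass's field theory. The dimension enters only through the concavity of one elementary function, which holds exactly when $(n-2)^2\le4(n-1)$. When concavity fails, the classical device of lamination gives Theorem \ref{thm:example}.

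\section{Proof of Theorems \ref{thm:beurling} and \ref{thm:angle}}

Theorem \ref{thm:beurling} is the case $\vartheta=\pi$ of Theorem \ref{thm:angle}. Fix $\vartheta$ and write $m=n-1$. In this section constants depend only on $n$ and $\vartheta$, unless stated otherwise.

We begin with the function \eqref{eq:U}. Define functions $\alpha$, $k$ and $Z$ of $\varphi\in[0,\vartheta)$ by
\begin{equation}\label{eq:akZ}
\tan\alpha=-\frac{f'}{\lambda f},\qquad k=\frac{\lambda\sin\varphi}{\cos\alpha},\qquad Z=\frac{k^{n-2}\tan\alpha}{m}.
\end{equation}
By conformal invariance we may write the $n$-Laplace equation on the cylinder $\R\times S^{n-1}$, with $t=\log|x|$. There $\sin\varphi\,|\nabla U|=kU$, and the equation becomes $(Zf^m)'=\lambda k^{n-2}f^m$. Equivalently,
\begin{equation}\label{eq:ode}
Z'=\frac{\lambda k^{n-2}}{\cos^2\alpha}=\frac{k^m}{\cos\alpha\sin\varphi}=\frac{k^n}{\lambda\sin^2\varphi}.
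\end{equation}

For $\vartheta=\pi$ the solution is explicit. Given $\alpha\in[0,\pi/2)$, put $\tau=\tan\alpha$ and $\beta=\arctan(m\tau)$, and set
\begin{equation}\label{eq:slit}
\lambda=\frac1n,\qquad \varphi=\alpha+\beta,\qquad f=\big(\cos\alpha\,\cos^{1/m}\beta\big)^{1/n}.
\end{equation}
Then $f$ extends to a smooth even function of $\varphi$, and $-f'/(\lambda f)=\tan\alpha$. Since $\sin\varphi=(n/m)\cos\alpha\sin\beta$, we get $k=(\sin\beta)/m$ and $Z=m^{-n}\sin^m\beta/\cos\beta$. Hence
\[
\frac{Z'}{Z}=\Big(\frac1\tau+m\tau\Big)\frac{\dd\beta}{\dd\varphi}
=\Big(\frac1\tau+m\tau\Big)\frac{m(1+\tau^2)}{n(1+m\tau^2)}=\frac{m}{n\sin\alpha\cos\alpha},
\]
which is \eqref{eq:ode}.

In all cases $Zf^m$ increases from $0$ to a finite positive limit. Thus $Z$ is a diffeomorphism of $(0,\vartheta)$ onto $(0,\infty)$, and $0<\alpha<\pi/2$. As $\varphi\to0$ we have $Z\asymp\varphi^m$ and $\alpha=O(\varphi)$. As $\varphi\to\vartheta$,
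\begin{equation}\label{eq:end}
Z^{-1/m}\asymp f\asymp
\begin{cases}\vartheta-\varphi,&\vartheta<\pi,\\ (\pi-\varphi)^{1/m},&\vartheta=\pi.\end{cases}
\end{equation}
Here, for $\vartheta<\pi$, we used that $f'(\vartheta)\neq0$ because the limit of $Zf^m$ is positive.

Next define two weights:
\begin{align*}
a&=\sin^2\alpha+m\cos^2\alpha,& b&=m\sin^2\alpha+\cos^2\alpha&&\text{if }n\le6,\\
a&=\frac{\sin\alpha+m\cos\alpha}{\sin\alpha+\cos\alpha},& b&=\frac{m\sin\alpha+\cos\alpha}{\sin\alpha+\cos\alpha}&&\text{if }n\ge7.
\end{align*}
In both cases $a+b=n$, $1\le a,b\le m$, and $b=1+O(\alpha)$. We multiply $G$ by $\kappa$, so that from now on $\kappa I\le G\le\kappa H^2I$, and we put $h=\kappa H$.

\begin{lemma}\label{lem:algebra}
Let $\xi,\nu\in\R^n$ with $|\nu|=1$, and set
\[
y=|\xi-(\xi\cdot\nu)\nu|,\qquad e=\A(x,\xi)\cdot\xi,\qquad P=h^{-1}\A(x,\xi)\cdot\nu .
\]
Then $y^n\le e$, and for all $\rho>0$ and $0<\alpha<\pi/2$,
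\begin{equation}\label{eq:tangent}
\frac{y\sin\alpha}{\rho}+\frac{|P|\cos\alpha}{\rho^m}\le\frac an\,\frac{e}{\rho^n}+\frac bn .
\end{equation}
\end{lemma}

\begin{proof}
By homogeneity we may take $\rho=1$. Let $\zeta=G^{1/2}\xi$, so that $|\zeta|^n=e$. Choose a unit vector $\nu'\perp\nu$ with $\xi\cdot\nu'=y$. The vectors $v_1=G^{-1/2}\nu'$ and $v_2=h^{-1}G^{1/2}\nu$ are orthogonal and have length at most $\kappa^{-1/2}$. Moreover $y=\zeta\cdot v_1$ and $P=|\zeta|^{n-2}\zeta\cdot v_2$. So $y^n\le e$. By the inequalities of Bessel and Cauchy--Schwarz, the left side of \eqref{eq:tangent} is at most $\kappa^{-1/2}\Gamma(e)$, where
\[
\Gamma(e)=\big(e^{2/n}\sin^2\alpha+e^{2m/n}\cos^2\alpha\big)^{1/2}.
\]
With $q=e^{2m/n}\cos^2\alpha/\Gamma^2\in(0,1)$, differentiation gives
\[
\frac{e\,\Gamma'}{\Gamma}=\frac{1+(n-2)q}{n},\qquad
\frac{e^2\,\Gamma''}{\Gamma}=\frac{q(1-q)(n-2)^2-m}{n^2}.
\]
If $n\le6$, then $(n-2)^2\le4m$ and $\Gamma$ is concave. It therefore lies below its tangent at $e=1$, which is $(ae+b)/n$. If $n\ge7$, we use instead
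\[
\frac{\Gamma(e)}{\sqrt2}\le\frac{e^{1/n}\sin\alpha+e^{m/n}\cos\alpha}{\sin\alpha+\cos\alpha},
\]
together with $e^{1/n}\le(e+m)/n$ and $e^{m/n}\le(me+1)/n$.
\end{proof}

We now construct the calibration. Regard $a$ and $b$ as functions of $\varphi$ through \eqref{eq:akZ}, and set
\[
Q(\varphi)=\sin^n\varphi\,\exp\Big(-n\int_0^\varphi\Big(1-\frac1{b(t)}\Big)\cot t\dd t\Big),
\]
\[
R(\varphi)=\int_0^\varphi\frac{nQ(t)}{b(t)\sin t}\dd t,\qquad
L(\varphi)=\int_0^\varphi\frac{a(t)Q(t)}{b(t)\sin^2t}\dd t .
\]
Then $Q'=(n/b)Q\cot\varphi=R'\cos\varphi$, and $Q,R\asymp\varphi^n$ near $0$. If $\vartheta=\pi$, then $b\le m$ gives $Q\le C\sin^{n/m}\varphi$ for $\varphi\ge\pi/2$. Hence $L_*=L(\vartheta)$ is finite in all cases. By \eqref{eq:end}, the increasing function $\cL=L\circ Z^{-1}$ on $[0,\infty)$ satisfies
\begin{equation}\label{eq:tail}
L_*-\cL(z)\le\min\{L_*,\,Cz^{-1/m}\}.
\end{equation}
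Let $w(z)=\cL'(z)$ for $z>0$, and $w(0)=0$. By \eqref{eq:ode},
\begin{equation}\label{eq:w}
w(Z)=\frac{\lambda aQ}{bk^n}.
\end{equation}

\begin{lemma}\label{lem:calibration}
For $\varphi,\theta\in(0,\vartheta)$ let
\[
W(\varphi,\theta)=L(\theta)+\frac{R(\varphi)-R(\theta)}{\sin\theta}.
\]
Then $W(\varphi,\varphi)=L(\varphi)$, and
\[
W_\varphi=\frac{nQ(\varphi)}{b(\varphi)\sin\varphi\,\sin\theta},\qquad
W_\theta\le-\frac{Q(\varphi)}{\sin^2\theta}<0 .
\]
\end{lemma}

\begin{proof}
Only the last assertion needs proof. Since $a-n=-b$,
\[
-\sin^2\theta\;W_\theta=Q(\theta)+(R(\varphi)-R(\theta))\cos\theta .
\]
As $R'>0$ and the cosine decreases, we have for either order of $\varphi$ and $\theta$
\[
Q(\varphi)-Q(\theta)=\int_\theta^\varphi R'(t)\cos t\dd t\le(R(\varphi)-R(\theta))\cos\theta .\qedhere
\]
\end{proof}

We turn to the function $u$. We may assume that it is a subsolution in a neighborhood of $\bar B^n$, and that
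\begin{enumerate}
\item[(i)] for $t\in E$, the area of $S(t)\cap\{u>0\}$ is strictly less than that of $S(t)\cap\{\varphi<\vartheta\}$;
\item[(ii)] $\nabla u(x)=0$ at almost every point $x$ at which $\nabla u(x)$ is parallel to $x$.
\end{enumerate}
To see this, replace $u$ by $(u(c+r_1x)-\varepsilon)^+$, where $r_1<1$ and $\varepsilon>0$, and replace $E$ by $(0,1)\cap r_1^{-1}E$. On a sphere where $u$ has a zero, either $\{u>\varepsilon/2\}$ is empty or $\{0<u<\varepsilon/2\}$ has positive area. So (i) holds for small $|c|$, by uniform continuity. Property (ii) holds for almost every $c$ by Fubini's theorem, because for fixed $x$ with $\nabla u(x)\ne0$ the points $c$ with $x-c$ parallel to $\nabla u(x)$ form a line. The estimate for the original function follows on letting $c\to0$, $\varepsilon\to0$ and $r_1\to1$.

Let $\sigma=\haus^{n-1}/\omega_{n-2}$ and $\ell=\haus^{n-2}/\omega_{n-2}$. For almost every $r$, the function $u_r(\nu)=u(r\nu)$ belongs to $W^{1,n}(S^{n-1})$. Define functions $y$, $e$, $P$ of $\nu\in S^{n-1}$ as in Lemma \ref{lem:algebra}, with $x=r\nu$ and $\xi=r\nabla u(r\nu)$. Then $y=|\nabla u_r|$, and by (ii), $e=P=0$ almost everywhere on $\{y=0\}$. For $s>0$ let $\Sigma_s$ be the reduced boundary of $\{u_r>s\}$ in $S^{n-1}$, and put
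\[
D(r,s)=\int_{\Sigma_s}\frac ey\dd\ell,\qquad F(r,s)=\int_{\{u_r>s\}}P\dd\sigma .
\]
By the coarea formula, $D(r,\cdot)$ is the density of the image of $e\dd\sigma$ under $u_r$, and we take a jointly measurable version of it. Likewise $F(r,\cdot)$ is absolutely continuous, with
\begin{equation}\label{eq:Fs}
F_s=-\int_{\Sigma_s}\frac Py\dd\ell .
\end{equation}

\begin{lemma}\label{lem:flux}
For almost every $(r,s)$ we have $F(r,s)=\Phi(r,s)$, where
\[
h\,\Phi(r,s)=\int_0^rD(t,s)\frac{\dd t}{t}+\frac{\mu(B(r)\cap\{u>s\})}{\omega_{n-2}} .
\]
\end{lemma}

\begin{proof}
Take $\chi\in C_c(0,1)$ and $\psi\in C_c(0,\infty)$. Put $\eta(r)=\int_r^1\chi$ and $\Psi(s)=\int_0^s\psi$. The test function $\eta(|x|)\Psi(u)$ gives
\[
\int\chi(|x|)\Psi(u)\,\A\cdot\frac{x}{|x|}\dd x=\int\eta(|x|)\psi(u)\,\A\cdot\nabla u\dd x+\int\eta(|x|)\Psi(u)\dd\mu ,
\]
where $\A=\A(x,\nabla u)$. By Fubini's theorem, the two sides are the integrals of $\omega_{n-2}hF$ and $\omega_{n-2}h\Phi$ against $\chi(r)\psi(s)\dd r\dd s$.
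\end{proof}

In particular $F\ge0$ on almost every sphere. Also, for almost every $s$, the function $\Phi(\cdot,s)$ is finite and non-decreasing, and $hr\Phi_r\ge D$ almost everywhere.

The following lemma is the main step. Its first part is a form of the oscillation inequality on spheres \cite[Lemma 1]{Gehring}.

\begin{lemma}\label{lem:sphere}
For almost every $r\in E$,
\begin{equation}\label{eq:osc}
\int_0^{M(r)}D(r,s)^{-1/m}\dd s\le C_0=\int_0^\pi(\sin\theta)^{-(n-2)/m}\dd\theta .
\end{equation}
If, in addition, $z(s)=F(r,s)/s^m$ is unbounded as $s\to0$, then
\begin{equation}\label{eq:main}
\int_0^{M(r)}w(z(s))\,\frac{D(r,s)}{s^n}\dd s\ge\lambda L_* .
\end{equation}
\end{lemma}

\begin{proof}
We fix $r$ and denote derivatives in $s$ by primes. For $0\le s<M(r)$ define $\theta(s)$ by
\[
\sigma(\{u_r>s\})=\int_0^{\theta(s)}\sin^{n-2}t\dd t .
\]
Then $\theta$ is non-increasing, and $0<\theta(s)\le\theta(0)<\vartheta$ by (i). The isoperimetric inequality on the sphere and the coarea formula give, for almost every $s$,
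\begin{equation}\label{eq:iso}
\ell(\Sigma_s)\ge\sin^{n-2}\theta,\qquad \int_{\Sigma_s}\frac{\dd\ell}{y}\le-\theta'\sin^{n-2}\theta .
\end{equation}
Since $e\ge y^n$, H\"older's inequality gives $\ell(\Sigma_s)^n\le D\,(\int_{\Sigma_s}y^{-1}\dd\ell)^m$. Hence $D^{-1/m}\le-\theta'(\sin\theta)^{-(n-2)/m}$, and \eqref{eq:osc} follows.

Where $z(s)>0$, define $\varphi(s)\in(0,\vartheta)$ by $Z(\varphi(s))=z(s)$. We evaluate $\alpha$, $k$, $a$, $b$ and $Q$ at $\varphi(s)$. Apply \eqref{eq:tangent} with this $\alpha$ and with
\[
\rho=\frac{sk}{\sin\theta},
\]
and integrate over $\Sigma_s$ against $\dd\ell/y$. By \eqref{eq:Fs} and \eqref{eq:iso},
\[
\frac{\cos\alpha\,\sin^m\theta}{k^m}\Big(\frac{k^{n-2}\tan\alpha}{s}-\frac{F'}{s^m}\Big)
\le\frac{a\sin^n\theta}{nk^n}\,\frac{D}{s^n}-\frac bn\,\theta'\sin^{n-2}\theta .
\]
By \eqref{eq:akZ}, the bracket equals $mz/s-F'/s^m=-z'$. By \eqref{eq:ode}, the left side is therefore $-\varphi'\sin^m\theta/\sin\varphi$. Multiply by $nQ/(b\sin^n\theta)$. Using \eqref{eq:w}, Lemma \ref{lem:calibration} and $\theta'\le0$, we obtain
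\begin{equation}\label{eq:diff}
\frac{w(z)}{\lambda}\,\frac{D}{s^n}\ge-\frac{nQ\,\varphi'}{b\sin\varphi\,\sin\theta}+\frac{Q\,\theta'}{\sin^2\theta}
\ge-W_\varphi\varphi'-W_\theta\theta' .
\end{equation}

Since $z$ is unbounded, we can choose $s_1$ with $\varphi(s_1)>\theta(0)$ and with $\varphi(s_1)$ as close to $\vartheta$ as we wish. Let $s_*\le M(r)$ be the first zero of $F$ after $s_1$, and let $s_1<s_2<s_*$. Write $W(s)=W(\varphi(s),\theta(s))$. On $[s_1,s_2]$ the function $\varphi$ is absolutely continuous, $\theta$ is non-increasing, and $W_\theta<0$. So $W(s)$ is the sum of an absolutely continuous function and a non-decreasing one. Integrating \eqref{eq:diff}, we get
\begin{equation}\label{eq:ends}
\frac1\lambda\int_{s_1}^{s_2}w(z)\frac{D}{s^n}\dd s\ge W(s_1)-W(s_2).
\end{equation}

It remains to estimate the end terms. Since $\theta(s_1)<\varphi(s_1)$ and $W_\theta<0$, we have $W(s_1)\ge L(\varphi(s_1))$. Also
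\[
W(\varphi,\theta)\le L(\varphi)+R(\varphi)/\sin\theta,
\]
as one sees by treating $\theta\ge\varphi$ and $\theta<\varphi$ separately. As $s\uparrow s_*$ we have $\varphi\to0$, and we claim that $R(\varphi)/\sin\theta\to0$. This is clear if $s_*<M(r)$, because then $\theta\ge\theta(s_*)>0$. If $s_*=M(r)$, then $F\asymp\varphi^m$ and H\"older's inequality give
\[
R(\varphi)\le C\varphi^n\le C\theta\int_{\{u_r>s\}}|P|^{n/m}\dd\sigma ,
\]
with $C$ now depending on $s_*$. The integral tends to $0$, since $y$, and hence $P$, vanishes almost everywhere on $\{u_r=M(r)\}$. This proves the claim. Letting $s_2\uparrow s_*$ in \eqref{eq:ends}, and then $\varphi(s_1)\to\vartheta$, we obtain \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:angle}]
Fix $r$, and write $M=M(r)$ and $\Lambda=\int_{E\cap(r,1)}\dd t/t$. We may assume that $M>0$ and $\Lambda>h$. Choose $r_0\in(r,1)$ with $\int_{E\cap(r,r_0)}\dd t/t=h$. By Lemma \ref{lem:flux} and Jensen's inequality,
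\[
\Phi(r_0,s)^{-1/m}\le\frac1h\int_{E\cap(r,r_0)}D(t,s)^{-1/m}\frac{\dd t}{t}.
\]
Since $M(t)\ge M$ for $t>r$, \eqref{eq:osc} yields
\begin{equation}\label{eq:yolk}
\int_0^M\Phi(r_0,s)^{-1/m}\dd s\le C_0 .
\end{equation}
Put $z(t,s)=\Phi(t,s)/s^m$. For $t>r_0$ we have $\Phi(t,\cdot)\ge\Phi(r_0,\cdot)$, so \eqref{eq:yolk} forces $z(t,\cdot)$ to be essentially unbounded near $0$. Thus \eqref{eq:main} holds for almost every $t\in E\cap(r_0,1)$.

For almost every $s$, the function $t\mapsto\cL(z(t,s))$ is non-decreasing, and its derivative is at least $w(z)D/(hts^m)$ almost everywhere. Together with \eqref{eq:tail} this gives
\[
\frac1h\int_{r_0}^1w(z)\frac{D}{s^m}\frac{\dd t}{t}\le L_*-\cL(z(r_0,s))\le\min\big\{L_*,\,Cs\,\Phi(r_0,s)^{-1/m}\big\}.
\]
Integrate against $\dd s/s$ over $(0,1)$. On the left we use \eqref{eq:main}. On the right we use the first bound for $s>M$, and the second bound and \eqref{eq:yolk} for $s<M$. The result is
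\[
\frac{\lambda L_*}{h}(\Lambda-h)\le L_*\log\frac1M+CC_0 .
\]
Hence $M\le C\exp(-\lambda\Lambda/h)$, as required.
\end{proof}

\section{Proof of Theorem \ref{thm:example}}

Let $n\ge7$ and $m=n-1$, and let $f$, $\alpha$, $Z$ be given by \eqref{eq:slit}. We use the variable $\chi=\log\tan(\varphi/2)\in\R$, for which $\sin\varphi=1/\cosh\chi$. In this section
\[
A=\sin^2\alpha,\qquad B=\cos^2\alpha,\qquad a=A+mB,\qquad b=mA+B .
\]
Consider the following functions of $(t,\chi)$:
\[
U=\exp(t/n)f,\qquad \Phi=ZU^m,\qquad J=U_t\Phi_\chi-U_\chi\Phi_t>0 .
\]
Here $\Phi$ is the stream function of $U$. By \eqref{eq:akZ} and \eqref{eq:ode}, $U_t\Phi_\chi=BJ$ and $-U_\chi\Phi_t=AJ$.

We shall choose locally Lipschitz perturbations $\tilde U$, $\tilde\Phi$ of $U$, $\Phi$ with Jacobian $\tilde J>0$, an increasing diffeomorphism $X$ of $\R$, and a large number $T$. These determine an axially symmetric function $u$ and a vector field $V$ on the cylinder, as follows. If $\theta$ is the angle between $x$ and $e_n$, define $(t,\chi)$ by
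\[
\log|x|=Tt,\qquad \log\tan(\theta/2)=X(\chi).
\]
Listing the components along $\log|x|$ and $\theta$, put
\[
u=\tilde U,\qquad V=\sin^{2-n}\theta\;\big(T\tilde\Phi_\theta,\,-\tilde\Phi_t\big).
\]
Then $\operatorname{div}V=0$ off the axis. Write
\[
\nabla u=(\xi_1/T,\,\xi_2),\qquad V\cdot\nabla u=\rho^n,\qquad V=\rho^{n-2}(T\eta_1,\,\eta_2).
\]
The quantities $\rho$, $\xi_i$, $\eta_i$ do not depend on $T$. Explicitly,
\[
\rho^n=\frac{\tilde J\cosh^mX}{X'},\qquad \xi_2=\frac{\tilde U_\chi\cosh X}{X'},\qquad
\rho^{n-2}\eta_1=\frac{\tilde\Phi_\chi\cosh^mX}{X'} .
\]
Without perturbation, $\xi_2^2/\rho^2=A$ and $\eta_1^2/\rho^2=B$. So in general
\begin{equation}\label{eq:defect}
\cD:=\frac{\xi_2^2+\eta_1^2}{\rho^2}
=Ap_1^2\Big(\frac{p_0}{jX'^{\,m}}\Big)^{2/n}+Bp_2^2\Big(\frac{p_0^m}{j^mX'}\Big)^{2/n},
\end{equation}
where
\[
p_0=\frac{\cosh X}{\cosh\chi},\qquad p_1=\frac{\tilde U_\chi}{U_\chi},\qquad p_2=\frac{\tilde\Phi_\chi}{\Phi_\chi},\qquad j=\frac{\tilde J}{J}.
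\]
Our aim is to make $\cD$ uniformly less than $1$.

At the point where $\alpha=\pi/4$ we have $\varphi=\pi/4+\arctan m>\pi/2$, and
\begin{equation}\label{eq:gain}
AB(n-2)^2>m,
\end{equation}
because $n\ge7$. Choose a compact interval $I\subset(0,\infty)$ of values of $\chi$ on which \eqref{eq:gain} holds, and a compact interval $I'$ in its interior. Let $\zeta$ be a smooth function of $\chi$, supported in $I$, with $0\le\zeta\le\zeta_0$ and $\zeta=\zeta_0$ on $I'$. With $d=(n-2)/n$, set
\[
c_1=\frac1n-Bd,\qquad c_2=\frac mn+Ad .
\]
Then $Ac_1+Bc_2=a/n$ and $c_1-c_2=-2d$. Define $\psi(\chi)$ on $I$ by
\[
\psi'=-\frac{2nd\,U_\chi\Phi_\chi}{bJ}>0;
\]
the right side does not depend on $t$. Let $S$ be a periodic Lipschitz function with $|S'|=1$ almost everywhere. For large $N$ put
\[
\tilde U=U+\frac{c_1\zeta U_\chi}{N\psi'}\,S(N(t+\psi)),\qquad
\tilde\Phi=\Phi+\frac{c_2\zeta\Phi_\chi}{N\psi'}\,S(N(t+\psi)).
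\]
Write $s=\zeta S'(N(t+\psi))$, so that $|s|=\zeta$. Up to errors $O(1/N)$, uniformly in $t$, we have $p_i=1+c_is$ for $i=1,2$, and
\[
j=1+(Ac_1+Bc_2)s+\frac{(c_1-c_2)U_\chi\Phi_\chi}{J\psi'}\,s=1+s .
\]

Next let $g$ be a smooth function which equals $1+2\exp(2m\chi)$ to the left of $I'$ and $-1$ to the right of $I'$. Both $g$ and $g'$ are bounded. Since $1\le a,b\le m$, we have
\begin{equation}\label{eq:g}
bg'-ag\tanh\chi\ge c>0\qquad\text{outside }I'.
\end{equation}
Indeed, for $\chi\le0$ the left side is at least $4m\exp(2m\chi)+|\tanh\chi|$. Between $0$ and $I'$ it is at least $m$. To the right of $I'$ it is at least $\tanh\chi$.

Take $X=\chi+\varepsilon g$ with small $\varepsilon>0$, and expand \eqref{eq:defect}. The term linear in $s$ vanishes, because $Ac_1+Bc_2=a/n$. The coefficient of $s^2$ is
\[
2ABd^2+\frac an-Ac_1^2-Bc_2^2=\frac{m-AB(n-2)^2}{n^2},
\]
which is negative on $I$ by \eqref{eq:gain}. Thus
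\begin{multline*}
\cD=1+\frac{m-AB(n-2)^2}{n^2}\,\zeta^2-\frac{2\varepsilon}{n}\,(bg'-ag\tanh\chi)\\
+O(\zeta^3+\varepsilon\zeta+\varepsilon^2+1/N).
\end{multline*}
Fix $\zeta_0$ small. Then, for some $c'>0$,
\[
\cD\le1-c'\zeta^2-\frac{2\varepsilon}{n}\,(bg'-ag\tanh\chi)+C\varepsilon^2+C/N .
\]
We use $\zeta=\zeta_0$ on $I'$ and \eqref{eq:g} elsewhere. Choosing first $\varepsilon$ small and then $N$ large, we obtain $\delta>0$ such that, almost everywhere,
\begin{equation}\label{eq:strict}
\xi_2^2+\eta_1^2\le(1-2\delta)\rho^2,\qquad \xi_1^2+\eta_2^2\le C\rho^2 .
\end{equation}
The second inequality holds on $I$ by compactness and homogeneity. Outside $I$ it holds because $\rho$, $\xi_1$ and $\eta_2$ are comparable to their unperturbed values.

We now produce the coefficients. Let $\xi=\nabla u$ and $\eta=V/\rho^{n-2}$, so that $\xi\cdot\eta=\rho^2$. Put $\Lambda_1=1/(1-\delta)$ and $\Lambda_2=(1-\delta)T^2$. For large $T$, \eqref{eq:strict} gives
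\[
|\eta|^2+\Lambda_1\Lambda_2|\xi|^2=T^2(\xi_2^2+\eta_1^2)+\xi_1^2+\eta_2^2\le(\Lambda_1+\Lambda_2)\,\xi\cdot\eta .
\]
With $\bar\Lambda=(\Lambda_1+\Lambda_2)/2$, this says that $|\eta-\bar\Lambda\xi|\le\frac12(\Lambda_2-\Lambda_1)|\xi|$. Let $O$ be a symmetric orthogonal matrix, depending measurably on the point, which takes the direction of $\xi$ to that of $\eta-\bar\Lambda\xi$. Set
\[
G=\bar\Lambda I+\frac{|\eta-\bar\Lambda\xi|}{|\xi|}\,O .
\]
Then $G\xi=\eta$, and the eigenvalues of $G$ lie in $[\Lambda_1,\Lambda_2]$. Hence $V=\A(x,\nabla u)$ for a structure with $H=(\Lambda_2/\Lambda_1)^{1/2}=(1-\delta)T$.

The map $\varphi\mapsto\theta$ is bi-Lipschitz on $[0,\pi]$. So $u$ is locally Lipschitz and $V$ is locally bounded off the closed ray in the direction $-e_n$. The rest of the axis has codimension at least two, so $\operatorname{div}V=0$ across it. By conformal invariance, $u$ is $\A$-harmonic in $\R^n$ minus the ray. Since $\tilde U\asymp U$, it is positive there and tends to zero on the ray. By the pasting lemma \cite[Chapter 7]{HKM}, $u$ is an $H$-subsolution in $\R^n$. Finally,
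\[
M(r)\asymp r^{1/(nT)}=r^{(1-\delta)/(nH)} .
\]
This proves Theorem \ref{thm:example}. \qed

\section{Proofs of the corollaries}

In this section $U$ is the function given by \eqref{eq:U} and \eqref{eq:slit}, extended by zero to the ray. It is $n$-subharmonic in $\R^n$, and $U\le1$ in $\bar B^n$. We recall that a boundary point which lies on a non-degenerate continuum in the complement is regular for the $n$-Laplacian \cite[Chapter 6]{HKM}.

\begin{proof}[Proof of Corollary \ref{cor:holder}]
Let $u$ be the extension of $g\in C^\gamma(\partial\Omega)$. Fix $x_0\in\partial\Omega$, and let $N(r)$ be the supremum of $|u-g(x_0)|$ over $\Omega\cap B(x_0,r)$. The functions $(\pm(u-g(x_0))-[g]_\gamma r^\gamma)^+$, extended by zero, are $n$-subharmonic in $B(x_0,r)$. They have a zero on every sphere about $x_0$, because the complement of $\Omega$ is connected and unbounded. By Theorem \ref{thm:beurling},
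\[
N(\varepsilon r)\le C\varepsilon^{1/n}N(r)+[g]_\gamma r^\gamma,\qquad 0<\varepsilon<1 .
\]
Fix $\varepsilon$ with $C\varepsilon^{1/n}\le\varepsilon^\gamma/2$ and iterate. This gives $N(r)\le Cr^\gamma$, uniformly in $x_0$. The interior gradient estimate for $n$-harmonic functions then gives $u\in C^\gamma(\bar\Omega)$.

For the last assertion, take $\Omega=B^n\cap\{U>0\}$ and $g=(2|x|-1)^+$. Then $u(0)=0$, while $u(te_n)\ge U(te_n)=t^{1/n}$ by the comparison principle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exp}]
Let $x\in K$ and let $r$ be small. Theorem \ref{thm:beurling} gives $u_K\le Cr^{1/n}$ in $B(x,4r)$. Testing with a cutoff function and using the Caccioppoli inequality, we get
\[
\mu_K(B(x,r))\le C\Big(\int_{B(x,2r)}|\nabla u_K|^n\Big)^{(n-1)/n}\le Cr^{(n-1)/n}.
\]
Since $\mu_K$ is finite and supported on $K$, this bound holds for all balls. Now we apply Cianchi's theorem \cite{Cianchi}, see also \cite[(11)]{FM}. It states that if $\mu(B(x,r))\le Cr^d$ with $0<d\le n$, then the integrals $\int\exp(d\,\omega_{n-1}^{1/(n-1)}|v|^{n/(n-1)})\dd\mu$ are bounded over all $v\in W_0^{1,n}(B^n)$ with $\|\nabla v\|_n\le1$.

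For sharpness, let $K$ be the segment $[-e_n/2,0]$. By comparison, $q=u_K-U\ge0$ in $B^n$, and $q=0$ on $K$. Let $\mu_U$ be the Riesz measure of $U$, and let $0\le\eta\in C_0^\infty(B(1/2))$. Test both equations with $\eta\,(1-q/\varepsilon)^+$, which equals $\eta$ on $K$, and subtract. The monotonicity of $\xi\mapsto|\xi|^{n-2}\xi$ gives
\[
\int\eta\dd\mu_K-\int\eta\dd\mu_U\ge-\int_{\{0<q<\varepsilon\}}\big(|\nabla u_K|^{n-1}+|\nabla U|^{n-1}\big)|\nabla\eta|\dd x .
\]
The right side tends to $0$ with $\varepsilon$. Hence, for $r<1/2$,
\[
\mu_K(B(r))\ge\mu_U(B(r))=cr^{(n-1)/n},
\]
where the equality holds by homogeneity and $c>0$ by the minimum principle. The functions $v=\min\{\log(1/r),\log(1/|x|)\}$, with $r\to0$, now show that the constant in the exponential cannot be increased.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wiman}]
Suppose that $\min_{S(r)}|g|\le T$ for all $r$, with $T>0$. The function $u=\log^+(|g|/T)$ is a subsolution for $G=J_g^{2/n}(Dg^{\mathsf T}Dg)^{-1}$, see \cite[Chapter 14]{HKM}. The eigenvalues of this matrix lie between $K_O^{-2/n}$ and $K_I^{2/n}$. So $u$ is an $H$-subsolution with $H=(K_OK_I)^{1/n}$, and it has a zero on every sphere about the origin. Theorem \ref{thm:beurling} gives $M(r)\le C(r/r_1)^\gamma M(r_1)$ for $r<r_1$. Letting $r_1\to\infty$ along a suitable sequence, we find that $u\equiv0$. Thus $g$ is bounded, and so it is constant by Liouville's theorem. This is a contradiction.
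\end{proof}

\end{document}
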